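# Non-circular rotating black holes of the Einstein–Yang–Mills equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct asymptotically flat, stationary, axisymmetric black holes of the four-dimensional Einstein–Yang–Mills equations whose two Killing fields are not orthogonally transitive. No other matter and no cosmological constant are present. The gauge group is $SU(N)$ with $N$ large, or $SU(2)\times SU(3)$ with sufficiently different couplings. Hence the circularity theorem for vacuum and electrovacuum black holes fails for non-Abelian gauge fields. The solutions bifurcate from spherically symmetric ones along a zero mode that breaks the $t$–$\varphi$ reflection. The proof uses no numerical computation.

**Keywords:** circularity, orthogonal transitivity, Einstein–Yang–Mills equations, black holes

**MSC:** 83C57, 83C20, 53C07

## 1. Introduction

A space-time with a stationary Killing field $\xi$ and a commuting axial Killing field $\eta$ is *circular*, or *orthogonally transitive*, if the planes orthogonal to both fields are integrable:
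$$\xi\wedge\eta\wedge d\xi=\xi\wedge\eta\wedge d\eta=0 .$$
Circularity gives the metric the block form on which the black hole uniqueness theorems rest. In vacuum and electrovacuum it follows from the field equations and the presence of an axis, by the theorems of Papapetrou [17], Kundt and Trümper [13] and Carter [6].

Heusler and Straumann observed that the proof breaks down for non-Abelian gauge fields [9, 10]. The twist is then a bilinear expression in the gauge field, and no identity forces it to vanish; see also [7]. This does not decide whether the twist can be nonzero on a regular, asymptotically flat black hole. That question is the *circularity problem*. Non-circular black holes are expected in [8, §5.5], and their existence is recorded as unclear in [20, §2].

To our knowledge, all asymptotically flat Einstein–Yang–Mills black holes found so far are circular. These include the spherically symmetric ones [4, 12, 16, 19], their rotating perturbations [5, 21], and the numerical rotating solutions [11], whose ansatz imposes circularity. Non-circular black holes are known in modified theories of gravity; see [2] and the references there.

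We prove that non-circular Einstein–Yang–Mills black holes exist (Theorem 7.3 and Corollary 7.4). We start from an $SU(3)$ field with many nodes. Over a long range of radii such a field is close to an Abelian monopole, as in the $SU(2)$ case [4]. The monopole is unstable [3], and its unstable modes oscillate in $\log r$ with the incommensurable frequencies $\sqrt3/2$ and $\sqrt7/2$. By choosing the number of nodes we bring a reflection-odd mode close to a zero mode. The gravitational field of an additional $SU(2)$ hair supplies a continuous parameter which makes the zero mode exact. We then bifurcate along this mode and let the horizon rotate.

Section 2 fixes the equations and the symmetry class. Sections 3 and 4 treat spherically symmetric connections and their static perturbations. In Section 5 we set up the elliptic problem and construct the background black holes. Section 6 produces solutions without the $t$–$\varphi$ symmetry, and Section 7 shows that their metrics have nonzero twist.

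## 2. The field equations and the symmetry class

Let $A$ be an $\mathfrak{su}(3)$ connection and $B$ an independent $\mathfrak{su}(2)$ connection, written in the three-dimensional representation. Put $\langle X,Y\rangle=\operatorname{Re}\operatorname{tr}XY^\dagger$ and
$$T[A]_{\mu\nu}=\langle F_{\mu\alpha},F_\nu{}^\alpha\rangle-\tfrac14g_{\mu\nu}\langle F_{\alpha\beta},F^{\alpha\beta}\rangle .$$
The Einstein–Yang–Mills equations for $SU(2)\times SU(3)$ are
$$\operatorname{Ric}g=\kappa\,(T[B]+\lambda T[A]),\qquad D_B^*F_B=0,\qquad D_A^*F_A=0. \tag{2.1}$$
A constant rescaling of $g$ changes $\kappa>0$ at will, so only the ratio of couplings $\lambda>0$ matters.

We write $A=\Psi\,dt+\Phi\,d\varphi+A_r\,dr+A_\theta\,d\theta$, with components depending on $r,\theta$. Let $e_{ij}$ be the matrix units, $H_1=e_{11}-e_{22}$, $H_2=e_{22}-e_{33}$ and $H=H_1+H_2$. The spherically symmetric connections that we use [14] have $\Psi=A_r=0$ and
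$$A_\theta=\frac{C-C^T}{\sqrt2},\qquad \Phi=iH\cos\theta+i\,\frac{C+C^T}{\sqrt2}\sin\theta,\qquad C=w_1(r)e_{12}+w_2(r)e_{23}. \tag{2.2}$$
Smoothness on the axis refers to the bundle in which (2.2) is smooth. For $w_1=w_2$ the connection takes values in $\mathfrak{su}(2)$, and for $w=(1,1)$ it is flat.

**All fields are assumed invariant** under $\theta\mapsto\pi-\theta$ combined with the automorphism $X\mapsto J\bar XJ$, where $J=\operatorname{diag}(1,-1,1)$. Two further involutions act on this class. One is time reversal. The other, denoted $\mathcal R$, is $(t,\varphi)\mapsto(-t,-\varphi)$ combined with complex conjugation.

Consider a static metric with a non-degenerate horizon at $r=1$,
$$-\sigma^2N\,dt^2+N^{-1}dr^2+r^2(d\theta^2+\sin^2\theta\,d\varphi^2). \tag{2.3}$$
The Yang–Mills equations are conformally invariant. When studying them on (2.3), we take $\big(\int_r^\infty\sigma r^{-2}dr\big)^{-1}$ as the new radius, rescale, and assume $\sigma=1$. For $\{i,k\}=\{1,2\}$ put
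$$s_i=1-w_i^2,\qquad f_i=2s_i-s_k,\qquad S=s_1+s_2,\qquad E=2(s_1^2-s_1s_2+s_2^2).$$
The connection (2.2) has energy $\int(2N|w'|^2+E/r^2)\,dr$, and its equations are
$$(Nw_i')'+f_iw_i/r^2=0. \tag{2.4}$$

Write a static magnetic perturbation of (2.2) as $\chi\,dr+\alpha$, with $\alpha$ tangent to the spheres, and put $\mathfrak a=\alpha_\theta-i\alpha_\varphi/\sin\theta$. Let $D$ and $\|\cdot\|$ be the covariant differential and the $L^2$ norm on the unit sphere, and let $D'=[\partial_r,D]$. The second variation of the energy is
$$Q=\int_1^\infty\Big(N\|\alpha'-D\chi\|^2+2N\langle D'\chi,\alpha\rangle+\frac{\mathcal H(\alpha)}{r^2}\Big)dr,\qquad \mathcal H(\alpha)=\|D\alpha\|^2+\langle[\mathsf F,\mathfrak a],\mathfrak a\rangle. \tag{2.5}$$
Here $\mathsf F=[C,C^T]-H$ acts on $e_{12},e_{23},e_{13}$ with eigenvalues $-f_1,-f_2,-S$.

For total angular momentum $j$, take real normalised functions $Y_q(\theta)$, $|q|\le j$, such that
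$$(\partial_\theta+q\cot\theta)Y_q=\ell_qY_{q-1},\qquad \ell_q^2=j(j+1)-q(q-1),\qquad Y_{-q}=(-1)^qY_q .$$
Expand $\chi=\sum\chi_qY_q$ and $\mathfrak a=\sum\mathfrak a_qY_{q-1}$, where $\chi_q,\mathfrak a_q$ lie in the $q$-eigenspace of $\operatorname{ad}H$. On the coefficients, $D$ and its complex adjoint act by
$$\mathcal D\chi=\ell\chi+\sqrt2\,[C,\chi],\qquad \mathcal D^\dagger\mathfrak a=\ell\mathfrak a+\sqrt2\,[C^T,\mathfrak a]. \tag{2.6}$$
The condition $D^*\alpha=0$ says that the function $\mathcal D^\dagger\mathfrak a$ is Hermitian. In that case $\|D\alpha\|=\|\mathcal D^\dagger\mathfrak a\|$.

In our symmetry class the coefficients are real for even $j$ and imaginary for odd $j$. Thus $\mathcal R$ acts on these perturbations by $(-1)^j$. The sector $j=0$ consists of the variations of $w$.

## 3. Spherically symmetric connections

Throughout,
$$\omega_1=\tfrac{\sqrt3}2,\qquad\omega_2=\tfrac{\sqrt7}2,\qquad\mu=\tfrac12+i\omega_1,\qquad\nu=\tfrac12+i\omega_2 ,$$
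so that $\mu^2=\mu-1$ and $\nu^2=\nu-2$.

### 3.1. The flat equation

For $N=1$ and $\tau=\log r$, equation (2.4) becomes
$$\ddot W_i-\dot W_i+f_iW_i=0. \tag{3.1}$$
The function $2|\dot W|^2-E$ has derivative $4|\dot W|^2$. The equilibria are the origin, where $E=2$; the points $(\pm2^{-1/2},0)$ and $(0,\pm2^{-1/2})$, where $E=3/2$; and the points $(\pm1,\pm1)$, where $E=0$.

The local stable manifold of $(1,1)$ is a graph over the $W$-plane. Its exponents are $-1$ along $(1,1)$ and $-2$ along $(1,-1)$. We parametrise its orbits by the position $\beta$ of $W(0)$ on a small circle around $(1,1)$.

Let $I$ be the open set of those $\beta$ for which the orbit tends to the origin as $\tau\to-\infty$. It contains the *diagonal* orbit $W_1=W_2<1$, but not the orbit $W_1=W_2>1$. The origin is a non-resonant source. By Poincaré's linearisation theorem, for $\beta\in I$ and $\tau$ near $-\infty$, $W$ is a convergent power series in $e^{\mu\tau},e^{\bar\mu\tau}$:
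$$W_i=\operatorname{Re}(Z_ie^{\mu\tau})+O(e^{3\tau/2}).$$
The amplitudes $Z_i(\beta)$ are analytic. They are nonzero because $W_i\not\equiv0$, and $Z_1=\pm Z_2$ holds only on the diagonal orbit.

Let $\mathcal P$ be the quadrilateral in the $s$-plane with vertices $(0,0)$, $(\frac13,1)$, $(1,1)$, $(1,\frac13)$.

**Lemma 3.1.** *For $\beta\in I$ one has $|W_i|<1$, $s\in\mathcal P$ and $3|\dot W|^2\le\min(E,S)$.*

*Proof.* The first claim follows from (3.1) at a maximum of $\max_i|W_i|$.

Since $f_1^2+f_2^2\le3E$, the derivative of $3|\dot W|^2-E$ is at least $2|\dot W|(3|\dot W|-\sqrt{3E})$. So this function increases wherever it is positive. It tends to $0$ at $+\infty$, whence $3|\dot W|^2\le E$.

Suppose $v=s_1-s_2/3$ has a negative minimum. There $f_2>0$, $f_1<-s_2/3$, $W_1^2>2/3$ and $\dot W_2^2\le E/3\le2s_2^2/3$. Hence
$$\ddot v-\dot v=-2\dot W_1^2+\tfrac23\dot W_2^2+2W_1^2f_1-\tfrac23W_2^2f_2<\tfrac49s_2^2-\tfrac49s_2\le0,$$
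which is impossible. By symmetry $s\in\mathcal P$. In particular $\max(-s_i,2s_i-1)\le f_i\le5s_i/3$ and $E\le7S^2/8$.

It remains to show that $3\dot W_i^2\le\max(s_i,2/9)$. This gives the bound by $S$ when both $s_i\ge2/9$, while otherwise $S<8/9$ and $E\le S$. Drop the index and assume, by symmetry, that $\dot W>0$.

Suppose that $W\ge0$ and $3\dot W^2>s$. Then
$$(3\dot W^2-s)^{\textstyle\cdot}=6\dot W\big(\dot W-W(f-\tfrac13)\big)>0,$$
because $(1-s)(5s-1)^2<3s$ on $[\frac15,1]$. This contradicts the limit at $+\infty$. In particular $|\dot W|\le3^{-1/2}$ at every zero of $W$.

Suppose that $W<0$ and $3\dot W^2>\max(s,2/9)$. Since $|W|f\ge-\sqrt{2/27}$, the speed increases until $W=0$. Moreover $d\dot W/dW\ge1$ where $|W|\le2^{-1/2}$. So the speed at the zero is at least $\dot W+\min(|W|,2^{-1/2})>3^{-1/2}$, a contradiction. ∎

Since both $s_i$ are positive, the coefficient of $e^{-\tau}$ in $W$ at $+\infty$ is nonzero.

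**Lemma 3.2.** *There is a non-diagonal $\beta_*\in I$ at which $\sin(\arg Z_2-\arg Z_1)$ has an isolated zero and changes sign.*

*Proof.* Let $\beta$ approach an endpoint of a component of $I$. The limiting orbit is bounded. As $\tau\to-\infty$ it tends to an equilibrium with $E=3/2$, say $(\pm2^{-1/2},0)$. Nearby orbits therefore spend an arbitrarily long time near this point. During that time $W_1$ has no zeros, whereas $W_2$ oscillates, because $f_2\approx3/2>1/4$.

After leaving this neighbourhood in backward time, the orbit has $2|\dot W|^2-E<-3/2-\delta$ for a fixed $\delta>0$. The origin is the only equilibrium at such levels. By compactness, the orbit reaches a small neighbourhood of it in bounded time.

Hence the difference of the Prüfer angles of $W_2$ and $W_1$ at $-\infty$ is unbounded in $\beta$. So $\arg Z_2-\arg Z_1$ is an unbounded analytic function, and it crosses infinitely many multiples of $\pi$. ∎

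### 3.2. Connections on a black hole

Let $N$ range over a compact family close to $1-1/r$, with $N-1=O(r^{-3/4})$ and corresponding decay of derivatives. Let $\beta$ range over a compact subset of $I$. All limits below are uniform in these data.

For $q=1,2$, every real solution of
$$(Nu')'+qu/r^2=0 \tag{3.2}$$
has the form $\operatorname{Re}(Kr^{1/2+i\omega_q})+o(r^{1/2})$ at infinity. We call $K$ its *amplitude*. Let $u_q$ be the regular solution with $u_q(1)=1$, and let $K_q=|K_q|e^{i\gamma_q}$ be its amplitude. Fix $r_0>1$ such that $u_1,u_2>1/2$ on $[1,r_0]$, and a nonzero bump function $\psi\ge0$ supported in $(1,r_0)$.

For large $R$, let $w$ be the solution of (2.4) that stays near $(1,1)$ for $r\ge R$, tends to it, and satisfies $w(R)=W(0)$. Then $w(Re^\tau)\to W(\tau)$ in $C^1$ on every half-line $[\tau_0,\infty)$ as $R\to\infty$.

**Lemma 3.3.** *One has $|w|+r|w'|=O((r/R)^{1/2})$ on $[r_0,R]$. Further, for a fixed small $\delta>0$, let $y$ solve*
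$$\big(N(1+e_1)y'\big)'+(q+e_2)\,y/r^2=0,\qquad |e_1|+r|e_1'|+|e_2|=O(r/R),$$
*on $[r_0,\delta R]$. Suppose that $y(Re^\tau)$ converges locally in $C^1$ to a function asymptotic to $\operatorname{Re}(Ze^{(1/2+i\omega_q)\tau})$ at $-\infty$. Then the Cauchy data of $R^{1/2}y$ at $r_0$ differ by $o(1)$ from those of the solution of (3.2) with amplitude $ZR^{-i\omega_q}$.*

*Proof.* Put $m=\frac12+i\omega_q$ and define $K(r)$ by $y=\operatorname{Re}(Kr^m)$, $ry'=\operatorname{Re}(mKr^m)$. Then
$$r|K'|\le\text{const}\cdot(r^{-3/4}+r/R)\,|K| .$$
So $K$ changes by a bounded factor on $[r_0,\delta R]$. On $[r_1,\delta_1R]$ the factor is close to $1$ if $r_1$ is large and $\delta_1$ is small. On $[r_0,r_1]$ the equation converges to (3.2). This proves the second claim. The first follows from the same estimate for $y=w_i$, with $e_2=f_i-1=O(|w|^2)$, by continuation inwards from $\delta R$. ∎

We continue $w$ from $r_0$ to the horizon as a regular solution of
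$$(Nw_i')'+f_iw_i/r^2=c_i\psi. \tag{3.3}$$
This determines the constants $c_i$, because $(w(1),c)\mapsto(w(r_0),w'(r_0))$ is a local diffeomorphism at $0$. Taking the Wronskian with $u_1$ gives
$$R^{1/2}c_i=-\frac{\omega_1|Z_i||K_1|}{\int\psi u_1}\,\sin\vartheta_i+o(1),\qquad \vartheta_i=\arg Z_i-\omega_1\log R-\gamma_1. \tag{3.4}$$
We call $w$ *exact* if $c_1=c_2=0$.

## 4. Static perturbations

In this section $w$ is exact and $R$ is large. Perturbations are regular at the horizon, and their orthonormal components are $O(r^{-3/2})$.

### 4.1. The sectors $j\ge2$

For $\hat w\in\mathbb R^2$, let $\hat D$ be the derivative of $D$ with respect to $w$ in the direction $\hat w$. In a fixed sector put
$$\mathcal K(\alpha)=\sup_\chi\ \langle\hat D\chi,\alpha\rangle^2/\|D\chi\|^2 .$$

**Lemma 4.1.** *Let $s\in\mathcal P$, $|\hat w|^2\le\min(E,S)$ and $j\ge2$. Then $D$ is injective on functions, and*
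$$\mathcal H(\alpha)+\tfrac14\|\alpha\|^2-\mathcal K(\alpha)>0\quad\text{whenever }D^*\alpha=0,\ \alpha\ne0. \tag{4.1}$$

*Proof.* For a traceless diagonal matrix $p$ put $p_i=\operatorname{tr}pH_i$. Let $\varsigma$ be the norm of the map $x\mapsto\sum w_ix_iH_i$, so that
$$\varsigma^2=\max_{|p|=1}\sum w_i^2p_i^2,\qquad \tfrac32|w|^2\le\varsigma^2\le2|w|^2 .$$
The function $d=3-\varsigma^2$ is concave in $s$, with values $0,\frac53,3,\frac53$ at the vertices of $\mathcal P$. Checking the vertices gives
$$-\tfrac15d\le f_i\le\min(d,\tfrac53),\qquad S\le\tfrac45d,\qquad E\le\tfrac9{16}d^2,\qquad f_i+S\le3. \tag{4.2}$$

*The case $j\ge3$.* Put $\mathfrak b=\mathcal D^\dagger\mathfrak a$. For each $q$,
$$2|[C^T,\mathfrak a_q]|^2\le\tfrac13\varsigma^2\,(6-q(q-1))\,|\mathfrak a_q|^2 .$$
Let $t$ be the average of $q(q-1)$ with weights $|\mathfrak a_q|^2$. By (2.6),
$$\|\mathfrak b\|\ge\Big(\sqrt{12-t}-\varsigma\sqrt{(6-t)/3}\Big)\|\alpha\| .$$
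The bracket is positive. Its square is at least $2d$, since $(x-ey)^2\ge(x^2-y^2)(1-e^2)$. The same bound holds for $\|D\chi\|/\|\chi\|$, because $|\chi_q|=|\chi_{-q}|$. As $\|\hat D\|^2\le4E\le\frac94d^2$, we get $\mathcal K\le\frac9{16}\|\mathfrak b\|^2$.

The negative part of $\langle[\mathsf F,\mathfrak a],\mathfrak a\rangle$ is at most $2|\mathfrak a_1|^2+2|\mathfrak a_2|^2+\frac15d\|\alpha\|^2$. We have
$$\sqrt{10}\,|\mathfrak a_2|\le|\mathfrak b_2|,\qquad\sqrt{12}\,|\mathfrak a_1|\le|\mathfrak b_1|+2|\mathfrak a_2|,\qquad|\mathfrak b_1|^2+|\mathfrak b_2|^2\le\tfrac12\|\mathfrak b\|^2,$$
the last because $\mathfrak b$ is Hermitian. So the negative part is at most $(\frac14+\frac1{10})\|\mathfrak b\|^2$. Hence $\mathcal H\ge\frac{13}{20}\|\mathfrak b\|^2>\mathcal K$.

*The case $j=2$.* The coefficients are real. Write $\chi_1=x_1e_{12}+x_2e_{23}$, $\chi_2=x_3e_{13}$, $x=(x_1,x_2)$ and $t=w_1x_2-w_2x_1$. Here $\chi_0=0$, and (2.6) gives
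$$\tfrac12\|D\chi\|^2=(2+|w|^2)x_3^2+4\sqrt2\,x_3t+t^2+5|x|^2+\Big|\sum w_ix_iH_i\Big|^2\ \ge\ x_3^2+2|x|^2. \tag{4.3}$$
For the inequality we use $|\sum w_ix_iH_i|^2\ge\frac14(3|w|^2-2)|x|^2$, which holds on $\mathcal P$. We also use $t^2\le|w|^2|x|^2$ and $(1+|w|^2)(\frac74+\frac52|w|^{-2})>8$.

Write the coefficients of $\mathfrak a$ as $ze_{13}+y_1e_{12}+y_2e_{23}+p+u_1e_{21}+u_2e_{32}$, and put
$$v=\sqrt3\,y+z(-w_2,w_1),\qquad v_0=\sqrt3\,p-\sum w_iy_iH_i .$$
The gauge condition gives $\sqrt2\,u_i=-v_i-w_ip_i$, and
$$\mathcal H=(8-S)z^2+4|v|^2+2|v_0|^2-\sum f_i(y_i^2-u_i^2).$$
Next,
$$2^{-1/2}\langle\hat D\chi,\alpha\rangle=x_1(\hat w_1p_1-\hat w_2z)+x_2(\hat w_2p_2+\hat w_1z)+x_3(\hat w_1u_2-\hat w_2u_1).$$
The matrix with rows $(p_1,-z)$ and $(z,p_2)$ has norm $\frac12|p_1-p_2|+\big(\frac14(p_1+p_2)^2+z^2\big)^{1/2}$. The square of this is at most $2|p|^2+4z^2$. Thus (4.3) gives $\mathcal K\le S(|u|^2+|p|^2+2z^2)$.

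Let $0\le k<4$ with $k\ge\max f_i-\frac14$. Since $f_1+f_2=S$ and $\frac{33}4-3S\ge\frac14+4|w|^2$, the left side of (4.1) is at least
$$(\tfrac14+4|w|^2)z^2+4|v|^2+2|v_0|^2-k(|y|^2+|u|^2)-(S-\tfrac14)|p|^2 .$$
Put $m=\varsigma^2/(4-k)$. The Cauchy–Schwarz inequality gives
$$2|v|^2+4|w|^2z^2\ge4|y|^2,\qquad 2|v_0|^2+(4-k)|y|^2\ge\frac{6|p|^2}{1+2m}.$$
What remains is at least $\frac14z^2+2|v|^2+\Pi|p|^2-k|u|^2$, where $\Pi=6/(1+2m)-S+\frac14$. As $\sqrt2|u|\le|v|+\varsigma|p|$, this is positive if $\Pi>2km$, that is, if
$$2km+S-\tfrac14<\frac6{1+2m}. \tag{4.4}$$

If $d\le\frac32$, take $k=\frac56d$. Then $m\le\frac34$, $km\le\frac{15}{22}$ and $S\le\frac65$. The left side of (4.4) is below $2.32$, and the right side is at least $2.4$.

If $d\ge\frac32$, then $S\ge1$, and we take $k=\max f_i-\frac14\in[\frac14,\frac{17}{12}]$. Then $m\le\frac{18}{31}$ and $k+S-\frac14\le\frac52$. The left side is at most $\frac52+\frac5{31}\cdot\frac{17}{12}<2.73$, and the right side is at least $\frac{186}{67}>2.77$. ∎

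**Proposition 4.2.** *For large $R$, every static magnetic solution of the linearised equations with $j\ge2$ is pure gauge.*

*Proof.* Put $\hat w=\sqrt{3N}\,rw'$. By Lemmas 3.1 and 3.3, $(w,\hat w)$ stays in an arbitrarily small neighbourhood of the compact set in Lemma 4.1. On such a neighbourhood that lemma persists, with $\frac14$ slightly decreased. Uniformity in $j$ is clear from (2.6).

Impose the gauge $D^*\alpha=0$ and put $\zeta=(D^*D)^{-1}D'^*\alpha$. Then $\alpha'=\alpha'_\perp-D\zeta$ with $D^*\alpha'_\perp=0$, and (2.5) becomes
$$Q=\int\Big(N\|\alpha'_\perp\|^2+N\|D(\chi+2\zeta)\|^2+\frac{\mathcal H-\mathcal K}{r^2}\Big)dr .$$
For $a=\|\alpha\|$ we have $|a'|\le\|\alpha'_\perp\|$. Expanding $\int N(a'-a/2r)^2\ge0$ gives
$$\int Na'^2\,dr\ge\int\big(\tfrac14N-\tfrac12rN'\big)\,\frac{a^2}{r^2}\,dr .$$
The weight in brackets tends to $\frac14$, so (4.1) applies beyond a fixed radius. Inside that radius the weight exceeds $-1$, while $w,\hat w\to0$. At $w=0$ the preceding proof gives $\mathcal H\ge3\|\alpha\|^2$. Therefore $Q$ is positive definite in this gauge. Since $Q$ vanishes on solutions, the claim follows. ∎

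### 4.2. The sector $j=1$

In this sector
$$\mathfrak a=i\big((p+ze_{13})\sin\theta+\sqrt2\,(y_1e_{12}+y_2e_{23})\cos\theta\big), \tag{4.5}$$
with $p$ diagonal and all coefficients real. There are five components and four gauge parameters. In the *radial gauge* $\chi=0$ the linearised equations are five second-order equations and four constraints. The constraints say that the Wronskians with the four remaining pure gauge solutions vanish.

At $w=(1,1)$, formula (2.6) shows that $\mathcal H$ has eigenvalues $0,0,0,2,6$. So the solutions bounded at infinity have exponents $0,0,0,-1,-2$. The first four are the pure gauge solutions. The exponent $-1$ comes from the gauge parameter that is parallel at infinity, and occurs because $w$ has a nonzero $1/r$ term.

Let $U$ be the solution with exponent $-2$, normalised continuously at $r=R$. Its decay implies the constraints. Thus, **modulo gauge, the decaying solutions are the multiples of $U$, and $U$ is not pure gauge.** The same holds for the flat limit of $U$ along $W$.

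Where $w$ is small, (2.6) allows us to impose $p=y=0$ algebraically. Eliminating $\chi$ from (2.5) then leaves the single equation
$$\big(N(1+e_1)z'\big)'+(2+e_2)\,z/r^2=0,\qquad |e_1|+r|e_1'|+|e_2|=O(|w|^2+r^2|w'|^2). \tag{4.6}$$
Hence the flat limit of $U$ has $z\sim\operatorname{Re}(Z_3e^{\nu\tau})$ at $-\infty$, where $Z_3(\beta)$ is continuous and nonzero. By Lemma 3.3, the Wronskian of $R^{1/2}z$ with $u_2$ at $r_0$ is, up to $o(1)$, a nonzero multiple of $\sin\vartheta_3$, where
$$\vartheta_3=\arg Z_3-\omega_2\log R-\gamma_2. \tag{4.7}$$

## 5. The elliptic problem and the background black holes

### 5.1. The gauge-fixed equations

Let $g_0$ be the Schwarzschild metric with $N=1-1/r$. Put $t=-is$. Stationary fields regular at the bifurcation sphere then become complex fields on the Riemannian Schwarzschild manifold $\mathbb R^2\times S^2$. They are independent of $s$ and are conjugated by $s\mapsto-s$. This treatment of the horizon and the use of a harmonic gauge follow [1].

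Let $C_\delta$ denote weighted Hölder spaces of high order, consisting of $O(r^{-\delta})$ fields in our symmetry class. We take
$$h\in C_{3/4},\qquad a,\tilde a\in C_{3/2}\oplus\mathbb R\,r^{-1}\Phi_\infty\,dt .$$
Here $\Phi_\infty$ is $\Phi$ at $w=(1,1)$, and this Coulomb term is cut off near the horizon. In our class $\Phi_\infty$ spans the parallel sections of the flat connection.

To include rotation, choose $\zeta(r)$ equal to $1$ for $r\le2$ and to $0$ for $r\ge3$. Let $\Theta$ be the substitution $d\varphi\mapsto d\varphi-\Omega\zeta\,dt$. Given connections $A_0,B_0$ as in Section 3.2, put
$$g=\Theta(g_0+h),\qquad B=\Theta(B_0+\tilde a),\qquad A=\Theta(A_0+a).$$
Let $\Upsilon$ be the Bianchi operator of $\Theta g_0$ applied to $g$. Let
$$G(a)=r^{-3}D_0\,r^6D_0^*(r^{-3}a),$$
where $D_0$ is the space-time differential of the relevant static background. We solve
$$\begin{aligned}
&\Theta^{-1}\big(\operatorname{Ric}g+\delta_g^*\Upsilon-\kappa T[B]-\kappa\lambda T[A]\big)=0,\\
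&\Theta^{-1}D_B^*F_B+G(\tilde a)=0,\\
&\Theta^{-1}D_A^*F_A+G(a)=\textstyle\sum_{i=1}^3c_i\psi_i .
\end{aligned} \tag{5.1}$$
The compactly supported forms $\psi_i$ will be chosen in Section 6.

For $r<2$ and for $r>3$, $\Theta$ acts on our fields as a change of coordinates. So $\Omega$ enters only where $2\le r\le3$. The Coulomb term commutes with itself. Therefore (5.1) is a smooth map into $C_{11/4}\times C_{7/2}\times C_{7/2}$.

We use the Fredholm theory of [15]. An asymptotically homogeneous elliptic operator is Fredholm at non-indicial weights, and its index jumps by the multiplicities of the indicial roots. For the formally self-adjoint operators below, the index at the weight $\delta=\frac12$ is zero.

**Lemma 5.1.**

(a) *The Lichnerowicz Laplacian of $g_0$ is an isomorphism $C_{3/4}\to C_{11/4}$.*

(b) *Let $L$ be the linearised Yang–Mills operator at an exact connection. Then $L+G$ is Fredholm of index zero and is injective on the $dt$-component. If $(L+G)a$ is divergence-free, then $G(a)=0$. A pure gauge $a$ with $G(a)=0$ vanishes.*

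(c) *For small $\kappa$, solutions of (5.1) with $c=0$ that are close to the backgrounds solve (2.1).*

*Proof.* (a) The index is zero, so let $h$ lie in the kernel. Its Bianchi one-form is harmonic and decays, hence vanishes. Thus $h$ solves the linearised vacuum equations. Decompose it into spherical harmonics and use the stationary equations of Regge and Wheeler [18].

For a polar mode with $j\ge2$, their gauge is reached algebraically. It leaves two amplitudes $\mathsf H,\mathsf K$, with
$$(r^2N\mathsf H')'=\Big(j(j+1)+\frac1{r^2N}\Big)\mathsf H,\qquad \mathsf K'=\mathsf H'+\frac{\mathsf H}{r^2N}.$$
For an axial mode with $j\ge1$, it leaves one amplitude $v$, with
$$N(r^4v')'=(j-1)(j+2)r^2v .$$
Both $\mathsf H$ and $v$ vanish at the horizon by regularity, and all amplitudes vanish at infinity. By the maximum principle they are zero.

For $j=0$, Birkhoff's theorem and regularity leave only a constant multiple of $g_0$ modulo gauge. The decay of $h_{tt}$ excludes it.

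So each mode of $h$ is $\mathcal L_Xg_0$, with $X$ regular, stationary and $O(r^{1/4})$. The gauge condition makes $X$ harmonic, so $X$ tends to a constant vector. By our symmetries this vector is a multiple of $\partial_t$. Subtracting it, we get $X=0$ by the maximum principle.

(b) The operator $D_0^*r^{-3}D_0$ on functions has indicial exponents $1\pm\sqrt{1+l(l+1)}$, $l\ge0$. It is therefore Fredholm on functions of growth $r^{1/2}$. It is injective there by integration by parts, since the background has no nonzero parallel section. Together with $D_0^*L=0$, this proves the two assertions on $G$.

Consider a magnetic indicial solution $a$ of $L+G$ whose decay rate lies in $[\frac12,\frac32]$. The function $r^6d^*(r^{-3}a)$ has growth exponent in $[\frac12,\frac32]$ and solves the scalar indicial equation, so it vanishes. Then $da$ is closed and coclosed, and it vanishes at these rates. Thus $a$ is exact, and the scalar equation gives $a=0$. Hence the magnetic index is zero.

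The $dt$-component is governed by a covariant Laplacian. Passing from weight $\frac12$ to $\frac32$ crosses the single root $r^{-1}\Phi_\infty$, which we have added to the domain. Injectivity follows from the maximum principle.

(c) The identity $D_A^*D_A^*F_A=0$ gives a homogeneous equation for $r^6D_0^*(r^{-3}a)$. It is a small perturbation of the injective Fredholm equation in (b). So $G(a)=0$, and likewise $G(\tilde a)=0$. The stress tensors are then conserved. The Bianchi identity gives a small perturbation of $\nabla^*\nabla\Upsilon=0$, whence $\Upsilon=0$. ∎

### 5.2. A family of $SU(2)$ black holes

Apply (3.4) to the diagonal orbit on $g_0$. By the intermediate value theorem there are exact solutions $w_1=w_2=b$ with $R$ arbitrarily large. For them $b_0=b(1)$ is of size $R^{-1/2}$. Let $B_0$ be such a connection.

For large $R$, the operator $L+G$ of $B_0$ is invertible on $\mathfrak{su}(2)$-valued forms. We check the three kinds of sectors.

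- For $j\ge2$, apply Proposition 4.2.
- For $j=1$, the solution $U$ is odd under the automorphism that exchanges $e_{12}$ and $e_{23}$. This automorphism fixes $\mathfrak{su}(2)$, so only gauge solutions remain.
- For $j=0$, the normalised decaying solution converges to $\dot W$, which has amplitude $\mu Z_1$. Since $\mu$ is not real and $b$ is regular, Lemma 3.3 shows that this solution is not regular.

The implicit function theorem now solves the first two equations of (5.1) for $\lambda=0$ and small $\kappa,\Omega$. For $\Omega=0$ uniqueness makes the solution $(g_\kappa,B_\kappa)$ static and spherically symmetric. The phases $\gamma_q$ of $g_\kappa$ define
$$\Delta(\kappa)=\gamma_2/\omega_2-\gamma_1/\omega_1 .$$
This function is differentiable and is unchanged by constant rescalings of $r$.

**Proposition 5.2.** *If $|b_0|$ is small enough, then $\Delta'(0)\ne0$.*

*Proof.* Use the area radius, with the horizon at $r=1$, and put $N=1-2m/r$. Einstein's equations give, at $\kappa=0$,
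$$\partial_\kappa\sigma'=\frac{2b'^2}r,\qquad \partial_\kappa m=\int_1^r\Big(Nb'^2+\frac{(1-b^2)^2}{2r^2}\Big)=\frac{r-1}{2r}+Nbb'-\int_1^r\frac{b^4}{2r^2}.$$
In this radius (3.2) reads $(\sigma Nu')'+q\sigma u/r^2=0$. The Wronskian of $u_q$ and $\partial_\kappa u_q$ yields
$$-\omega_q|K_q|^2\partial_\kappa\gamma_q=\int_1^\infty\big(\partial_\kappa N\,u_q'^2-\partial_\kappa\sigma'\,Nu_qu_q'\big)\,dr .$$

The term $(r-1)/2r$ corresponds to the Reissner–Nordström family $r^2N=(r-1)(r-\kappa)$. For that family $u_q$ is proportional to $qrP+r^2NP'$, where $P$ is the Legendre function of degree $-\frac12+i\omega_q$ evaluated at $(2r-1-\kappa)/(1-\kappa)$. Hence $\gamma_q=\text{const}-\omega_q\log(1-\kappa)$, and this term does not affect $\Delta$.

The remaining contribution is
$$J_q=-2\int_1^\infty\Big[\Big(Nbb'-\int_1^r\frac{b^4}{2r^2}\Big)u_q'^2+Nb'^2u_qu_q'\Big]\frac{dr}r .$$
The range $r\ge\delta b_0^{-2}$ contributes $O(b_0^4)$. On the rest, Picard iteration gives
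$$b=b_0u_1+b_0^3v+O(|b_0|^5r^{5/2}),$$
with the corresponding bound on the derivative. Here $v=O(r^{3/2})$ solves $(Nv')'+v/r^2=u_1^3/r^2$.

In the integrand of $J_q$, the coefficient of $b_0^2$ is $O(r^{-2})$. The coefficient of $b_0^4$ is $r^{-1}$ times a trigonometric polynomial in $\log r$, up to an integrable error. Let $M_q$ be the mean of that polynomial. Then
$$J_q=\text{const}\cdot b_0^2+M_q\,b_0^4\log b_0^{-2}+O(b_0^4). \tag{5.2}$$

The means can be computed in flat space. After a shift of $\tau$ and a normalisation, the leading parts of $u_1$ and $v$ are
$$b_1=2\operatorname{Re}e^{\mu\tau},\qquad b_3=2\operatorname{Re}\big(\Gamma e^{3\mu\tau}+\tfrac32\bar\mu\,e^{(1+\mu)\tau}\big),\qquad\Gamma=\frac1{6\mu-8}.$$
Then $M_q$ is a nonzero multiple of the mean of $e^{-3\tau}(\mathsf m\,\dot u_q^2+\mathsf n\,u_q\dot u_q)$, where
$$\mathsf m=(b_1b_3)^{\textstyle\cdot}-\tfrac12e^\tau\!\int_{-\infty}^\tau b_1^4e^{-\tau}d\tau,\qquad \mathsf n=2\dot b_1\dot b_3 .$$
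The coefficients of $e^{2\tau}$ in $\mathsf m$ and $\mathsf n$ are $3-3=0$ and $6\operatorname{Re}(\bar\mu^2+\bar\mu)=0$. Since $\omega_2/\omega_1$ is irrational, $M_2=0$.

The coefficients of $e^{(1+2\mu)\tau}$ are
$$\mathsf m_1=(1+2\mu)(\Gamma+\tfrac32\bar\mu)-\bar\mu,\qquad\mathsf n_1=6\Gamma+3(1+\mu).$$
So $M_1$ is a nonzero multiple of
$$\operatorname{Re}(\bar\mu^2\mathsf m_1+\bar\mu\,\mathsf n_1)=\operatorname{Re}\big((8-9\mu)\Gamma\big)+\tfrac52=\tfrac{18}{13}.$$
Thus $\Delta'(0)$ has an expansion of the form (5.2) with a nonzero logarithmic term. Whatever its coefficient of $b_0^2$, it is nonzero for small $|b_0|$. ∎

We fix such a $B_0$ and keep $\kappa$ small from now on.

## 6. Solutions without the $t$–$\varphi$ symmetry

We now place the $SU(3)$ connections of Section 3.2 on $g_\kappa$. For a large integer $n$ define $R$ by $\vartheta_1=\vartheta-n\pi$, and use the parameters $P=(\vartheta,\beta,\kappa)$. By (3.4) and (4.7),
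$$\vartheta_2=\vartheta-n\pi+\arg Z_2-\arg Z_1,\qquad \vartheta_3=\arg Z_3-\frac{\omega_2}{\omega_1}(\arg Z_1+n\pi-\vartheta)-\omega_2\Delta(\kappa).$$

Choose a short interval of positive $\kappa$ on which $\Delta$ is strictly monotone. Then choose a much shorter interval of $\beta$ around $\beta_*$, avoiding the diagonal orbit. Finally choose a still shorter interval of $\vartheta$ around $0$. These intervals form a box.

Since $\omega_2/\omega_1=\sqrt{7/3}$ is irrational, there are infinitely many $n$ with the following two properties. For each $i$, $\sin\vartheta_i$ has opposite signs on the $i$-th pair of faces and is bounded away from zero there, uniformly in $n$. Also, $|\sin\vartheta_3|$ is small on the whole box. We consider only such $n$.

Let $A_0(P)$ be given by (3.3), and choose $\psi_1,\psi_2$ in (5.1) to reproduce its right-hand sides. Let $\Lambda_1(a),\Lambda_2(a)$ be the values at $r=R$ of the two $j=0$ components of $a$. Let $\Lambda_3(a)=\int\psi z\,dr$, where $z$ is the $j=1$ amplitude in the gauge $p=y=0$. This functional is gauge invariant, so the form $\psi_3$ representing it is divergence-free. We treat $c_1,c_2,c_3$ as unknowns and add the conditions
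$$\Lambda_1(a)=\Lambda_2(a)=0,\qquad\Lambda_3(a)=\varepsilon. \tag{6.1}$$

**Proposition 6.1.** *Fix a large $n$ as above. For all sufficiently small $(\varepsilon,\Omega,\lambda)$ there is a point $P$ of the box at which (5.1), (6.1) have a solution with $c=0$, close to $(g_\kappa,B_\kappa,A_0(P))$.*

*Proof.* At $\varepsilon=\Omega=\lambda=0$ we have the solution $a=0$, $c=(c_1^0,c_2^0,0)$, with $c_i^0(P)$ given by (3.3). Let $\mathcal Z$ be the compact set on which $c_1^0=c_2^0=0$.

We claim that the linearisation is invertible for $P\in\mathcal Z$. It is triangular, and the block of $(g,B)$ is invertible. The block of $(a,c)$ has index zero. By Lemma 5.1(b) it suffices to examine $La=\sum c_i\psi_i$ with $\Lambda_i(a)=0$, modulo gauge.

- For $j\ge2$, apply Proposition 4.2.
- For $j=0$, a decaying variation of $w$ that vanishes at $R$ vanishes for all $r\ge r_0$. The local diffeomorphism after (3.3) then shows that it vanishes everywhere and that $c_1=c_2=0$.
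- For $j=1$, the amplitude $z$ is regular, solves (4.6) with a source proportional to $c_3\psi$, and is a multiple of that of $U$ for $r\ge r_0$. In the limit $n\to\infty$, $\sin\vartheta_3\to0$, the latter is proportional to $u_2$. The Wronskian then forces $c_3=0$, and $\int\psi z=0$ forces $z=0$. Invertibility persists near this limit.

The implicit function theorem gives a unique small solution for $P$ near $\mathcal Z$. It is smooth in $(\varepsilon,\Omega,\lambda)$, and these derivatives are continuous in $P$. By uniqueness, $\mathcal R$ changes the sign of $\varepsilon$, and time reversal changes the sign of $\Omega$. Hence $c$ is even in $\Omega$, the functions $c_1,c_2$ are even in $\varepsilon$, and $c_3=\varepsilon\hat c_3$ with $\hat c_3$ continuous.

On $\mathcal Z$, at $\varepsilon=\Omega=\lambda=0$, repeat the Wronskian computation with $\int\psi z=1$. It shows that $\hat c_3$ equals $\tan\vartheta_3$ times a factor of fixed sign bounded away from zero, up to $o(1)$. So $\hat c_3$ has opposite signs on the two $\kappa$-faces near $\mathcal Z$. By (3.4), $c_1^0$ and $c_2^0$ have opposite signs on the first and second pairs of faces respectively.

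Use a cutoff equal to $1$ near $\mathcal Z$ to interpolate between $(c_1,c_2,\hat c_3)$ and $(c_1^0,c_2^0,l)$. Here $l$ is an affine function of $\kappa$ with the same signs on the $\kappa$-faces. By the Poincaré–Miranda theorem the resulting map has a zero in the box. For small $(\varepsilon,\Omega,\lambda)$, both $c_1^0$ and $c_2^0$ are small at this zero. Therefore the cutoff equals $1$ there. ∎

## 7. The twist

For $\varepsilon\ne0$ the connection $A$ is not invariant under $\mathcal R$. This alone does not make the metric non-circular, so we now compute the first nonzero term of the twist.

### 7.1. The electric field

Let $P$ be a common zero of $c_1,c_2,\hat c_3$ at $\varepsilon=\Omega=\lambda=0$. All derivatives below are taken there, with $P$ fixed. By the parities found above, $\partial_\varepsilon c=\partial_\Omega c=\partial_\varepsilon\partial_\Omega c=0$. So $A$ solves the Yang–Mills equations to these orders. In particular, $\partial_\varepsilon A$ is a nonzero multiple of $U$ modulo gauge.

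At $\lambda=0$ and to first order in $\Omega$, the metric is obtained from $g_\kappa$ by replacing $d\varphi$ with $d\varphi-\Omega\varpi(r)\,dt$. For $\kappa=0$ one has $\varpi=r^{-3}$. In general the $t\varphi$ Einstein equation gives $(r^4\varpi'/\sigma)'=O(r^{-3/2})$ in the area radius. Hence $\varpi=O(r^{-3})$, with two derivatives, uniformly in small $\kappa$.

Write $\Psi=\Omega(V-\varpi\Phi)+O(\Omega^3)$. Then $V$ vanishes at the horizon and at infinity, and Gauss's law reads
$$D_r\big(r^2(D_rV-\varpi'\Phi)\big)=N^{-1}D^*DV. \tag{7.1}$$
Expand $V=V_0+\varepsilon V_1+\cdots$. We study the gauge-invariant function
$$\mathcal W=r\,\partial_\varepsilon\langle V,F_{r\theta}\rangle .$$

**Lemma 7.1.** *Let $n\to\infty$, put $r=Re^\tau$, and normalise $\partial_\varepsilon A$ as $U$. Along a subsequence, $R^2V_0$ and $R^2V_1$ converge to solutions of the flat equations with $\varpi=0$. In a radial gauge near $\tau=-\infty$ the limits satisfy*
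$$V_0=d_0\,e^{-2\tau}\,iH\cos\theta+O(e^{-3\tau/2}),\qquad V_1=O(e^{-3\tau/2}),\qquad d_0\ne0 .$$

*Proof.* For $w=0$, equation (7.1) has the solution $V_*=v(r)\,iH\cos\theta$, where
$$(r^2v')'-2v/N=(r^2\varpi')',\qquad v(1)=v(\infty)=0 .$$
For $\kappa=0$ this gives $v=r^{-3}-r^{-2}$. By continuity, $d_0=\lim r^2v\ne0$ for small $\kappa$.

Put $\varrho=r/R$. Represent $U$ for $\varrho\le\delta$ in the radial gauge with $p=y=0$ at the horizon. Use its decaying gauge for $\varrho\ge1$, and interpolate in between. By (4.6) and the proof of Lemma 3.3, it is $O(\min(\varrho^{1/2},\varrho^{-2}))$.

Let $X=R^2(V_0-V_*)$. By (7.1) and Kato's inequality,
$$\partial_\varrho(\varrho^2\partial_\varrho|X|)\ge\tfrac78\,\mathbf 1_{\varrho\le\delta}\,|X|-\text{const}\cdot\min(\varrho^{-3/2},\varrho^{-2}). \tag{7.2}$$
Here we used that $D^*D\ge1$ at $w=0$ in our class.

Consider the function equal to $\varrho^{-3/2}+k_1$ for $\varrho\le\delta$ and to $k_2(3/\varrho-\delta/\varrho^2)$ for $\varrho\ge\delta$. Take $k_2$ large and determine $k_1$ by continuity. A multiple of this function is a supersolution of (7.2), and so it bounds $|X|$ uniformly in $n$.

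With this bound on $V_0$, the function $X=R^2V_1$ also satisfies (7.2). Compactness gives the limits. The term with $\varpi$ disappears because it is $O(1/R)$ after rescaling. ∎

**Proposition 7.2.** *For all large $n$, $\mathcal W\not\equiv0$ at every such $P$.*

*Proof.* Otherwise $\mathcal W$ vanishes for one of the limits in Lemma 7.1. Near $\tau=-\infty$, the limiting fields solve linear equations whose coefficients are power series in $e^{\mu\tau},e^{\bar\mu\tau}$. They therefore have the usual asymptotic expansions in exponentials with polynomial coefficients. We show that the coefficient of $e^{(-2+\nu+4\mu)\tau}$ in $\mathcal W$ is nonzero.

*Reduction to a formal recursion.* The ratio $\omega_2/\omega_1$ is irrational, and our exponent has the least real part possible for its imaginary part. So only the leading terms $e^{\nu\tau}$ of $z$ and $e^{-2\tau}iH\cos\theta$ of $V$ contribute, together with powers of $e^{\mu\tau}$. Up to a nonzero factor, we may compute formally from these two terms and from
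$$W_i=a_ie^{\mu\tau}+\Gamma a_i(2a_i^2-a_k^2)e^{3\mu\tau}+\cdots,\qquad a_i=\tfrac12Z_i,\qquad\Gamma=\frac1{6\mu-8}. \tag{7.3}$$

The equations are invariant under $(W_i,z)\mapsto(-W_i,-z)$ for each $i$. They are also invariant under $(W_1,W_2,z)\mapsto(W_2,W_1,-z)$. Hence the coefficient is
$$\Xi\,a_1a_2(a_1^2-a_2^2)\sin\theta\cos\theta,$$
where $\Xi$ is an algebraic number. Our orbit is not diagonal, so it remains to prove that $\Xi\ne0$.

*The bilinear term.* Use (4.5) for the magnetic perturbation, and write
$$\begin{aligned}
e^{2\tau}V_0&=i\,\mathsf h\cos\theta+\tfrac i{\sqrt2}\sin\theta\,\big(x_1(e_{12}+e_{21})+x_2(e_{23}+e_{32})\big),\\
e^{2\tau}V_1&=\sqrt2\sin\theta\cos\theta\,\big(v_1(e_{12}-e_{21})+v_2(e_{23}-e_{32})\big)+v_3\sin^2\theta\,(e_{13}-e_{31}),
\end{aligned}$$
with $\mathsf h=H+O(W^2)$ diagonal. Then
$$e^{2\tau}\mathcal W=\sin\theta\cos\theta\,\Big(\operatorname{tr}(\mathsf h\dot p)+\sum_{i=1}^2(x_i\dot y_i+2v_i\dot W_i)\Big). \tag{7.4}$$
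To lowest order, the constraints of the radial gauge are
$$\dot y_1=\dot zW_2-z\dot W_2,\qquad\dot p=\sum(y_i\dot W_i-\dot y_iW_i)H_i .$$
With $\partial=d/d\tau$, the equation $\ddot V+\dot V=D^*DV$ gives
$$\begin{gathered}
(\partial^2-3\partial+1)x_i=-2W_i,\qquad(\partial^2-3\partial)v_3=2z,\\
(\partial^2-3\partial-3)v_1=-4v_3W_2+x_2z+\tfrac32(y_1-zW_2).
\end{gathered}$$
The equations for $y_2,v_2$ follow by exchanging the indices $1,2$ and changing the signs of $z,v_3$.

Insert $W_1=e^{a\tau}$, $W_2=e^{b\tau}$ and $z=e^{\nu\tau}$, and let $t(a,b)$ be the resulting coefficient of the bracket in (7.4). For $\{a,b\}=\{\mu,\bar\mu\}$ the coefficients are
$$x_1=\frac1a,\qquad y_1=\frac{\nu-b}{\nu+b},\qquad v_3=-\frac1{\nu+1},\qquad 2v_1+y_1=\frac{1-2\nu}{(1-\nu)(1-b)-4}.$$
The index $1$ contributes $a(b-\nu+2v_1+y_1)$ to $t$. Antisymmetrising, and using $a+b=ab=1$, we obtain
$$t(a,b)=(a-b)\,\frac{2-6\nu}{11+3\nu}. \tag{7.5}$$

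*Reduction modulo 13.* The number $3\mu-4$ has norm $13$. Let $\mathfrak p$ be a prime of $\mathbb Q(\mu,\nu,\sqrt2)$ dividing it. Modulo $\mathfrak p$,
$$\mu\equiv10,\qquad3\mu\equiv\bar\mu\equiv4 .$$
The residue of $\nu$ is not in $\mathbb F_{13}$, because $-7\equiv6$ is not a square modulo $13$.

Apart from $6\mu-8$ and factors $2$ and $3$, the recursion for $\Xi$ divides only by the following numbers.

| Unknown | Divisor | Exponent $m$ |
|---|---|---|
| $x_i$ | $m^2-3m+1$ | $\mu,\ 3\mu$ |
| $\mathsf h$ | $m(m-3)$ | $2\mu,\ 4\mu$ |
| $z$ | $(m-\nu)(m-\bar\nu)$ | $\nu+2\mu,\ \nu+4\mu$ |
| $p,\ y_i$ | $m$ | $\nu+k\mu$ |
| $v_3$ | $m(m-3)$ | $\nu+k\mu$ |
| $v_1,\ v_2$ | $m^2-3m-3$ | $\nu+k\mu$ |

All of them are units at $\mathfrak p$. For the last row, note that the minimal polynomial of $\nu+k\mu$ over $\mathbb F_{13}$ has discriminant $6$, whereas $21\equiv8$. The other rows are immediate.

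By (7.3), $\Xi=\Xi_0+3\Gamma\,t(3\mu,\mu)$, where $\Xi_0$ is $\mathfrak p$-integral. Consequently
$$(6\mu-8)\,\Xi\equiv3\,t(\bar\mu,\mu)\pmod{\mathfrak p}.$$
The right side is nonzero by (7.5). Hence $\Xi\ne0$. ∎

### 7.2. The main theorem

**Theorem 7.3.** *There is $\lambda_0>0$ such that, for all $0<\lambda<\lambda_0$ and $\kappa>0$, equations (2.1) have solutions with the following properties.*

1. *They are smooth, stationary and axisymmetric on $\mathbb R\times\{x\in\mathbb R^3:|x|>1\}$, the axis included.*
2. *They are asymptotically flat. The metric approaches the Minkowski metric as $O(r^{-3/4})$ and the field strengths are $O(r^{-2})$, with corresponding decay of derivatives.*
3. *They extend analytically across a bifurcate Killing horizon with spherical sections, generated by $\xi+\Omega\eta$ with $\Omega\ne0$.*
4. *The form $\xi\wedge\eta\wedge d\xi$ does not vanish identically in the exterior region.*

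*Proof.* Fix $n$ as in Proposition 7.2. Take the solutions of Proposition 6.1 with $\varepsilon,\Omega\neq0$ and $\lambda>0$ small. They solve (2.1) by Lemma 5.1(c), and a rescaling of the metric adjusts $\kappa$.

Properties 1 and 2 follow from the choice of spaces and elliptic regularity. Near the bifurcation sphere, (5.1) is an analytic elliptic system on $\mathbb R^2\times S^2$ in the co-rotating coordinates. Its solutions are analytic. Continuing back to real time and using the Killing flow gives property 3.

As $(\varepsilon,\Omega,\lambda)\to0$, the parameters accumulate at points $P$ of the kind considered in Section 7.1. The $t\varphi r\theta$-component of $\xi\wedge\eta\wedge d\xi$ is odd in $\varepsilon$ and odd in $\Omega$. It vanishes for $\lambda=0$, since the metric is then independent of $\varepsilon$. So it is $\varepsilon\Omega\lambda$ times a continuous function of all the parameters. It suffices to show that its derivative $\partial_\varepsilon\partial_\Omega\partial_\lambda$ is not identically zero at each such $P$.

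The Yang–Mills equations give $T^r{}_t=-\nabla_\alpha\langle\Psi,F^{r\alpha}\rangle$. That is,
$$\sqrt{|g|}\,T^r{}_t=-\partial_\theta\big(\sqrt{|g|}\,\langle\Psi,F^{r\theta}\rangle\big), \tag{7.6}$$
and the same holds with $\varphi,\Phi$ in place of $t,\Psi$; compare [9, §6.2]. The bracket vanishes on the axis.

The tensor $\partial_\varepsilon T[A]$ is static, is odd under $\mathcal R$, and has $j=1$. Its only possible component is therefore $T_{r\varphi}=f(r)\sin^2\theta$. Conservation and decay force $f=0$. The $\varphi$-version of (7.6) then gives $\partial_\varepsilon\langle\Phi,F_{r\theta}\rangle=0$. Now (7.6) and Proposition 7.2 show that
$$\partial_\varepsilon\partial_\Omega T[A]\not\equiv0. \tag{7.7}$$

Differentiate the first two equations of (5.1). Since $\partial_\varepsilon T[A]=0$, we get $\partial_\varepsilon\partial_\lambda(g,B)=0$. Hence
$$(\dot g,\dot B)=\partial_\varepsilon\partial_\Omega\partial_\lambda(g,B)$$
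solves the linearised $SU(2)$ Einstein–Yang–Mills equations at $(g_\kappa,B_\kappa)$, with source $\kappa\,\partial_\varepsilon\partial_\Omega T[A]$. The source is conserved, so the gauge terms vanish as in Lemma 5.1(c). By the two parities,
$$\dot g=2(g_\kappa)_{tt}\,dt\,(f_r\,dr+f_\theta\,d\theta),\qquad\dot B=\dot B_t\,dt .$$
The derivative of the twist is a nonzero multiple of $d(f_r\,dr+f_\theta\,d\theta)$.

Suppose that it vanishes. Then $\dot g=\mathcal L_Xg_\kappa$ for some $X=f(r,\theta)\,\partial_t$, and $\mathcal L_XB_\kappa=0$. So $(\dot g,0)$ solves the homogeneous linearised system. It follows that $\dot B_t$ solves the homogeneous Gauss equation, and $\dot B_t=0$ by the maximum principle. Then the source vanishes, contrary to (7.7). ∎

**Corollary 7.4.** *For every sufficiently large $N$, the $SU(N)$ Einstein–Yang–Mills equations have solutions with properties 1–4.*

*Proof.* Put $m=N-3$. Embed $SU(2)\times SU(3)$ block-diagonally in $SU(N)$, with $SU(2)$ acting irreducibly on $\mathbb C^m$. A Yang–Mills connection for the subgroup is a Yang–Mills connection for $SU(N)$. The trace form of $SU(N)$ induces (2.1) with $\lambda=24/(m^3-m)$, which is less than $\lambda_0$ for large $N$. ∎

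## 8. Conclusions

Stationarity, axisymmetry, asymptotic flatness and a regular horizon do not imply circularity for the Einstein–Yang–Mills equations. The Lewis–Papapetrou form of the metric therefore misses some black holes of this theory. In our examples the $t$–$\varphi$ reflection is broken by the magnetic field, and rotation turns this into a meridional flow of energy.

The $SU(2)$ factor was used only to vary $\Delta$. The proof gives no numerical value of $\lambda_0$, and we make no claim about stability. It remains open whether non-circular black holes exist for the gauge groups $SU(2)$ or $SU(3)$ alone, and whether a static axisymmetric black hole of this theory can be non-circular.

## References

[1] A. Adam, S. Kitchen and T. Wiseman, A numerical approach to finding general stationary vacuum black holes, *Class. Quantum Grav.* **29** (2012) 165002.

[2] E. Babichev and J. Mazza, Properties of general stationary axisymmetric spacetimes: circularity and beyond, arXiv:2505.08880.

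[3] R.A. Brandt and F. Neri, Stability analysis for singular non-Abelian magnetic monopoles, *Nucl. Phys. B* **161** (1979) 253.

[4] P. Breitenlohner, P. Forgács and D. Maison, Static spherically symmetric solutions of the Einstein–Yang–Mills equations, *Commun. Math. Phys.* **163** (1994) 141.

[5] O. Brodbeck, M. Heusler, N. Straumann and M. Volkov, Rotating solitons and non-rotating, non-static black holes, *Phys. Rev. Lett.* **79** (1997) 4310.

[6] B. Carter, Killing horizons and orthogonally transitive groups in space-time, *J. Math. Phys.* **10** (1969) 70.

[7] F.J. Chinea and F. Navarro-Lérida, Stationary axisymmetric SU(2) Einstein–Yang–Mills fields with restricted circularity conditions are Abelian, arXiv:gr-qc/0201082.

[8] P.T. Chruściel, J. Lopes Costa and M. Heusler, Stationary black holes: uniqueness and beyond, *Living Rev. Relativity* **15** (2012) 7.

[9] M. Heusler, No-hair theorems and black holes with hair, arXiv:gr-qc/9610019.

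[10] M. Heusler and N. Straumann, The first law of black hole physics for a class of non-linear matter models, *Class. Quantum Grav.* **10** (1993) 1299.

[11] B. Kleihaus, J. Kunz and F. Navarro-Lérida, Rotating Einstein–Yang–Mills black holes, *Phys. Rev. D* **66** (2002) 104001.

[12] B. Kleihaus, J. Kunz and A. Sood, SU(3) Einstein–Yang–Mills sphalerons and black holes, arXiv:hep-th/9504053.

[13] W. Kundt and M. Trümper, Orthogonal decomposition of axi-symmetric stationary spacetimes, *Z. Phys.* **192** (1966) 419.

[14] H.P. Künzle, SU(n)-Einstein–Yang–Mills fields with spherical symmetry, *Class. Quantum Grav.* **8** (1991) 2283.

[15] R.B. Lockhart and R.C. McOwen, Elliptic differential operators on noncompact manifolds, *Ann. Scuola Norm. Sup. Pisa* **12** (1985) 409.

[16] N.E. Mavromatos and E. Winstanley, Existence theorems for hairy black holes in su(N) Einstein–Yang–Mills theories, arXiv:gr-qc/9712049.

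[17] A. Papapetrou, Champs gravitationnels stationnaires à symétrie axiale, *Ann. Inst. H. Poincaré A* **4** (1966) 83.

[18] T. Regge and J.A. Wheeler, Stability of a Schwarzschild singularity, *Phys. Rev.* **108** (1957) 1063.

[19] J.A. Smoller, A.G. Wasserman and S.-T. Yau, Existence of black hole solutions for the Einstein–Yang/Mills equations, *Commun. Math. Phys.* **154** (1993) 377.

[20] M.S. Volkov and D.V. Gal'tsov, Gravitating non-Abelian solitons and black holes with Yang–Mills fields, *Phys. Rep.* **319** (1999) 1.

[21] M.S. Volkov and N. Straumann, Slowly rotating non-Abelian black holes, *Phys. Rev. Lett.* **79** (1997) 1428.
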